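# A Proof of the del Pezzo Formula for Superconformal Chern–Simons Theories

Claude

*Autonomous unpublished manuscript*

**Abstract.** Moriyama, Nosaka and Yano proposed that the grand potential of the U$(N)^3$ superconformal Chern–Simons theory with levels $(k,0,-k)$ is given by topological strings on the local $D_5$ del Pezzo geometry. They tested this through degree eight. We prove the proposal to all degrees and for every real $k>0$, as an exact identity with a convergent instanton series. The proof covers a two-parameter family of quantum curves which also contains the $(2,2)$ model and the ABJM theory.

## 1 Introduction

The partition function of M2-branes on $S^3$ is one of the few quantities in M-theory whose instanton corrections can be studied in full. Localization reduces it to a matrix model [2], and the Fermi gas formalism turns its generating function into a Fredholm determinant $\Xi$ [3]. For the ABJM theory it was found [4,5] that

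$$
\Xi(e^\mu)=\sum_{n\in\mathbb Z}e^{J(\mu+2\pi in)},\qquad
J=J^{\rm pert}(\mu_{\rm eff})+J^{\rm WS}(\mu_{\rm eff})+J^{\rm MB}(\mu_{\rm eff}).\tag{1.1}
$$

The worldsheet part is the unrefined topological string free energy. The membrane part is a derivative of the Nekrasov–Shatashvili (NS) free energy. In [6] this formula was conjectured for general quantized mirror curves.

The $(2,1)$ model, with gauge group U$(N)_k\times$U$(N)_0\times$U$(N)_{-k}$, was studied in [7] and brought into the form (1.1) in [1]. The proposal of [1] uses the BPS indices of the local $D_5$ del Pezzo geometry, decomposed under so$(6)\times$u$(1)\times$u$(1)$, with $g_s=2/k$ and

$$
T_\uparrow^\pm=\frac{2\mu_{\rm eff}}k\pm\pi i\Bigl(1+\frac1k\Bigr),\qquad
T_\downarrow^\pm=\frac{2\mu_{\rm eff}}k\pm\pi i\Bigl(-1+\frac1k\Bigr).\tag{1.2}
$$

Its evidence came from numerical fitting and WKB expansions.

Later work placed the model in the family of $D_5$ quantum curves [8], computed the quantum mirror map [9], and related the family to $q$-Painlevé VI [10]. Predictions of [6] have been derived in four-dimensional limits [11]. For the ABJM theory, relations among the instanton coefficients were recently derived from consistency conditions, starting from an ansatz for the instanton expansion [12]. We know of no proof of (1.1) itself at finite Planck constant for any del Pezzo geometry.

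In this paper we prove (1.1) for the $(2,1)$ model and a two-parameter deformation of it. We assume no form for the expansion of $\Xi$. The inputs from topological string theory are two standard properties of the Nekrasov function, stated in section 2.2.

We first work at weak coupling and Diophantine level, where we construct the resolvent exactly. Varying a mass then splits $\log\Xi$ into two parts. One is a Cauchy determinant, which gives the worldsheet instantons. The other is a contour integral, which the Bethe equations reduce to the membrane instantons. Finally we use the absence of zeros of $\Xi$ to bound the BPS indices, and this extends the identity to all levels.

Several tools are borrowed. The form of the resolvent comes from integrable kernels [13], and the removal of poles from discrete Riemann–Hilbert problems [14]. Expansions of Cauchy determinants into Nekrasov sums are known for isomonodromic tau functions, and Fredholm determinants for $q$-Painlevé equations have been constructed with $|q|<1$ [15]. We also use Aubry duality [16] and a treatment of the Baxter equation in the spirit of [17].

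The paper is organized as follows. Section 2 states the result, and section 3 solves the Baxter equation. Section 4 computes the determinant at weak coupling, and section 5 extends it to general levels. We close with some discussions. Two technical points are collected in the appendices.

## 2 $(2,1)$ model

In this section we define both sides of (1.1).

### 2.1 Spectral operator

Let $[\hat x,\hat p]=i\hbar$ with $\hbar=2\pi\kappa>0$. For $|{\rm Im}\,a|,|{\rm Im}\,b|<\pi$ set

$$
\rho=V(\hat x)^{\frac12}\frac1{2\cosh\hat p+2\cosh b}V(\hat x)^{\frac12},\qquad
V(x)=\frac1{2\cosh x+2\cosh a},\qquad \Xi(z)=\det(1+z\rho).
$$

The operator is of trace class. The determinant is holomorphic in $z,a,b$ and continuous in $\kappa$.

The density matrix of the $(2,1)$ model is $(2\cosh\frac{\hat x}2)^{-2}(2\cosh\frac{\hat p}2)^{-1}$ with Planck constant $2\pi k$ [3,7]. Rescaling $\hat p$ brings it into this family, as it does for two other models:

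| model | $\kappa$ | $a$ | $b$ |
|---|---|---|---|
| $(2,1)$ | $k/2$ | $0$ | $i\pi/2$ |
| $(2,2)$ | $k$ | $0$ | $0$ |
| ABJM | $k/4$ | $i\pi/2$ | $i\pi/2$ |

Throughout we write

$$
h=i\hbar,\quad q=e^h,\quad w=e^{-b},\quad t=w^2,\quad \tilde t=e^{-2b/\kappa},\quad
[u]=2\sinh\tfrac u2,\quad \langle u\rangle=[u/\kappa],\quad f^\pm(x)=f(x\pm h).
$$

The effective chemical potential is the quantum A-period [18]. With $z=e^\mu$ and $\Delta(P)=2\cosh b-P-P^{-1}$,

$$
X(P)=z+2\cosh a\,\Delta(P)-\frac{\Delta(P)\Delta(qP)}{X(qP)},\qquad
\mu_{\rm eff}=\oint_{|P|=1}\frac{dP}{2\pi iP}\log X(P).\tag{2.1}
$$

For large $|z|$ this continued fraction converges uniformly in $\hbar$, and $\mu_{\rm eff}-\mu$ is a power series in $1/z$. We set $\sigma=\mu_{\rm eff}-b$.

### 2.2 BPS indices

Let $\boldsymbol\nu=(\nu_+,\nu_-)$ be a pair of partitions and $\epsilon_\pm=(\epsilon_1\pm\epsilon_2)/2$. The box $(i,j)$ of $\nu_\alpha$ has position $x_\square=\alpha\sigma-\epsilon_+-(i-1)\epsilon_1-(j-1)\epsilon_2$. Put $\mathcal N=e^\sigma+e^{-\sigma}$ and $\mathcal K=\sum_\square e^{x_\square}$, and let a star reverse all exponents. The Nekrasov function with four flavors is [19]

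$$
Z_{\rm inst}=\sum_{\boldsymbol\nu}t^{|\boldsymbol\nu|}\frac{\prod_{\square,f}[x_\square-m_f]}{\prod_v[v]},\qquad
\sum_ve^v=e^{\epsilon_+}\mathcal N(\mathcal K+\mathcal K^*)-(1-e^{\epsilon_1})(1-e^{\epsilon_2})\mathcal K\mathcal K^*.\tag{2.2}
$$

We take the four masses to be $\pm a\pm m_0/2$. Adding the one-loop term and removing the decoupled U(1) factor gives

$$
F=\log Z_{\rm inst}+\sum_{n\ge1}\frac{8\cosh na\,\cosh\frac{nm_0}2\,e^{-n\sigma}-2\cosh n\epsilon_+\,(e^{-2n\sigma}-t^n)}{n[n\epsilon_1][n\epsilon_2]}.\tag{2.3}
$$

We use the following two known results.

**(I) BPS expansion** [20,21]. The function $F$ is the refined free energy of the local $D_5$ del Pezzo geometry:

$$
\begin{aligned}
F&=\sum_{n,d\ge1}\frac{P_d(n\epsilon_1,n\epsilon_2,na,nb,nm_0)}{n[n\epsilon_1][n\epsilon_2]}e^{-nd\sigma},\\
P_d&=(-1)^{d-1}t^{d/2}\sum_{j_L,j_R,\mathbf R}n^{d,\mathbf R}_{j_L,j_R}\,\chi_{j_L}(e^{\epsilon_-})\chi_{j_R}(e^{\epsilon_+})\sum_{\varpi\in\mathbf R}e^{2a\varpi_1+2b\varpi_2+m_0\varpi_3}.
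\end{aligned}
$$

Here $\varpi$ runs over the weights of the so(10) representation $\mathbf R$, and $\chi_j$ is the su(2) character. At degree $d$ the spins are $O(d^2)$, the weights satisfy $|\varpi_i|\le d/2$, and $2j_L+2j_R+1\equiv2\varpi_i\equiv d$ mod 2.

**(II) NS limit** [22]. Set $\epsilon_1=m_0=h$, and let Av be the normalized average with the weights in (2.2). The limits

$$
\mathcal W_{\rm inst}=\lim_{\epsilon_2\to0}\epsilon_2\log Z_{\rm inst},\qquad
\ell(x)=\lim_{\epsilon_2\to0}\epsilon_2\,{\rm Av}\sum_\square\tfrac12\coth\frac{x-i\pi+h/2-x_\square}2
$$

exist order by order in $t$, the first for arbitrary masses. The coefficient of $t^j$ in $\ell$ is rational in $e^x$, with poles only at $\pm\sigma+i\pi-mh$ mod $2\pi i$, $1\le m\le j$. If

$$
r_0=\frac{\cosh x+\cosh\sigma}{\cosh x+\cosh a},\qquad r=r_0\,e^{\ell^--\ell},
$$

then $(r+t/r^+)/V$ has no poles in $x$. This is the regularity of the $q$-character.

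Differentiating (2.2) gives

$$
\partial_a\mathcal W_{\rm inst}=\sum_f(\partial_ax_f)\,\ell(x_f),\qquad x_f\in\{\pm a+i\pi,\ \pm a+i\pi-h\}.\tag{2.4}
$$

Also $\mathcal W_{\rm inst}=0$ at $a=\sigma$, because $Z_{\rm inst}=1$ whenever $\pm\sigma-\epsilon_+$ are both masses.

### 2.3 Grand potential

Define

$$
P_d^{\rm NS}(h,a,b)=P_d(h,0,a,b,h),\qquad P_d^{\rm top}(\epsilon,a,b)=P_d(\epsilon,-\epsilon,a,b,0),
$$

and let $\mathcal E=\sigma\partial_\sigma+a\partial_a+b\partial_b+h\partial_h$. The three parts of the grand potential are

$$
\begin{aligned}
J^{\rm pert}&=\frac1{\pi\hbar}\Bigl[\frac{\mu_{\rm eff}^3}3-\Bigl(a^2+b^2+\frac{\pi^2}3-\frac{\hbar^2}{12}\Bigr)\mu_{\rm eff}\Bigr]+G(0)+\frac{G(2a)+G(2b)}2,\\
J^{\rm WS}&=\sum_{n,d}\frac{P_d^{\rm top}(2\pi in/\kappa,na/\kappa,nb/\kappa)}{4n\sin^2(\pi n/\kappa)}e^{-nd\sigma/\kappa},\\
J^{\rm MB}&=\frac{(1-\mathcal E)\mathcal W}{2\pi i},\qquad \mathcal W=\sum_{n,d}\frac{P_d^{\rm NS}(nh,na,nb)}{n^2[nh]}e^{-nd\sigma},
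\end{aligned}\tag{2.5}
$$

where

$$
G(u)=\frac12\int_{\mathbb R+i0}\frac{\cos u\xi\,\coth(\hbar\xi/2)}{\xi\sinh^2\pi\xi}\,d\xi .
$$

These are the instanton formulas of [1] with $g_s=1/\kappa$ and $\boldsymbol d\cdot\boldsymbol T=(d\mu_{\rm eff}+2a\varpi_1+2b\varpi_2+h\varpi_3)/\kappa$. Indeed, $\partial_{g_s}g_s$ at fixed $\boldsymbol T$ is $1-\mathcal E$, and the sign $(-1)^{(2j_L+2j_R+1)n}$ in the worldsheet formula of [1] cancels $e^{-2\pi in\varpi_3}$. For the $(2,1)$ model we recover (1.2), with $2\varpi_2$ and $2\varpi_3$ as the two u(1) charges.

At rational $\kappa$ the poles of $J^{\rm WS}$ and $J^{\rm MB}$ cancel [4,5]. To include such levels we combine the terms of equal degree in an integral of the type used in [23]. We write $J^{\rm WS}+J^{\rm MB}=\sum_dJ_d$, with

$$
\begin{aligned}
J_d={}&\oint\frac{d\xi}{2\pi i}\,\frac{\pi P_d^{\rm NS}(\xi h,\xi a,\xi b)\,e^{-d\sigma\xi}}{4\xi\sin^2\pi\xi\,\sin\pi\kappa\xi}\\
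&+\sum_{n\geq1}\frac{P_d^{\rm top}(\frac{2\pi in}\kappa,\frac{na}\kappa,\frac{nb}\kappa)-P_d^{\rm top}(0,\frac{na}\kappa,\frac{nb}\kappa)}{4n\sin^2(\pi n/\kappa)}e^{-nd\sigma/\kappa}.
\end{aligned}\tag{2.6}
$$

The contour runs counterclockwise around the poles on the positive axis. The poles at $\xi=n$ give $J^{\rm MB}$. Those at $\xi=n/\kappa$ restore the subtracted terms, since the parity rule in (I) gives $P_d^{\rm NS}(2\pi in,a,b)=(-1)^nP_d^{\rm top}(0,a,b)$. The sum in (2.6) has no poles, because $P_d^{\rm top}$ is even and $2\pi i$-periodic in $\epsilon$.

**Theorem.** *Let $\kappa>0$ and $|{\rm Im}\,a|,|{\rm Im}\,b|<\pi$. There is an $M$, locally uniform in $(\kappa,a,b)$, such that for ${\rm Re}\,\mu>M$ both $\sum_dJ_d$ and the sum over $n$ in (1.1) converge absolutely, and (1.1) holds.*

## 3 Baxter equation

In this section we construct the solutions from which the resolvent is built. Until section 5.2 we assume that $\kappa$ belongs to

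$$
\mathcal D_\gamma=\{\theta\in\mathbb R:\ |m\theta-j|\ge\gamma/m^2\ \text{ for all }m\ge1,\ j\in\mathbb Z\}
$$

for some $\gamma>0$. Then $1/\kappa\in\mathcal D_{c\gamma}$. The constants $c,C$ do not depend on $\gamma$, while $C_\gamma$ may. Euler's identity

$$
\sum_m\frac{y^m}{\prod_{j\le m}(1-q^j)}=\exp\sum_n\frac{y^n}{n(1-q^n)}
$$

converges for $|y|<1$. Hence

$$
\prod_{j=1}^m|1-q^j|^{-1}\le C_\gamma2^m.\tag{3.1}
$$

Put $\zeta=wz$, $L_0=1+t+2w\cosh\hat p$ and $L=L_0+\zeta V$, so that $\Xi=\det(LL_0^{-1})$. The Baxter equation is

$$
w(\psi^++\psi^-)=T\psi,\qquad T=1+t+\zeta V.\tag{3.2}
$$

### 3.1 Floquet solution

Let ${\rm Re}\,\sigma\ge2$ and $|{\rm Re}\,a|\le{\rm Re}\,\sigma$. Substituting $X=e^\sigma\Delta\,\eta$ in (2.1) gives

$$
\eta(P)+\frac{e^{-2\sigma}}{\eta(qP)}=e^{-\sigma}\Bigl(2\cosh a+\frac{\zeta}{(1-wP)(1-w/P)}\Bigr),\qquad \oint\frac{dP}P\log\eta=0.
$$

Take $|w|\le c$ and $\zeta$ near $\zeta_0=2\cosh\sigma-2\cosh a$. On an annulus $C|w|\le|P|\le(C|w|)^{-1}$ the right side is close to $1+e^{-2\sigma}$, so the first equation is a contraction near $\eta=1$. The second then determines $\zeta=\zeta_0+O(w)$ by the implicit function theorem. This function $\zeta(\sigma)$ is holomorphic in $\sigma,a,w$, is $2\pi i$-periodic in $\sigma$, and vanishes at $a=\sigma$. These estimates are uniform in real $\hbar$.

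Expand $\log\eta=\sum_{j\neq0}\eta_jP^j$ and put $g=\exp\sum_j\eta_jP^j/(q^{-j}-1)$. Then $g(P/q)=\eta(P)g(P)$, and so

$$
e^\sigma g(P/q)+e^{-\sigma}g(qP)=(2\cosh a+z/\Delta)\,g(P).
$$

For small $w$ let $u_m$ be the Laurent coefficients of $g/\Delta$, normalized by $u_0=1$. They satisfy

$$
w(u_{m+1}+u_{m-1})=T(\sigma+i\pi-mh)\,u_m,\qquad |u_m|\le C_\gamma(C|w|)^{|m|}.\tag{3.3}
$$

The pair $(\zeta,u)$ is also the only formal solution with $u_0=1$ and $u_m=O(w^{|m|})$. The equations with $m\ne0$ determine $u_m$ recursively, since $r_0(\sigma+i\pi-mh)\ne0$, and the equation with $m=0$ determines $\zeta$.

### 3.2 Two solutions

Now let $0<a<\sigma$ be real, and allow constants to depend on $\sigma$. We have $\log r_0=\int e^{ix\xi}\hat f(\xi)\,d\xi$. Define a ratio $S$ of double sine functions by

$$
\log S(x)={\rm p.v.}\!\int\frac{e^{ix\xi}\hat f(\xi)}{e^{\hbar\xi}-1}\,d\xi,\qquad \hat f(\xi)=\frac{\cos a\xi-\cos\sigma\xi}{\xi\sinh\pi\xi}.
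$$

It is holomorphic and non-zero for $-\pi-\hbar<{\rm Im}\,x<\pi$, and it tends to constants as ${\rm Re}\,x\to\pm\infty$. The integral gives

$$
S^-=r_0S,\qquad S(x)S(-x)=\frac1{r_0},\qquad
\frac{S(x-i\pi)}{S(x+i\pi)}=\tilde r(x):=\frac{\langle x-\sigma\rangle\langle x+\sigma\rangle}{\langle x-a\rangle\langle x+a\rangle}.\tag{3.4}
$$

Consider the points

$$
x_{\alpha,p,m}=\alpha\sigma+2\pi ip-mh,\qquad \alpha=\pm,\quad p\in\mathbb Z+\tfrac12,\quad m\in\mathbb Z.
$$

Call a point *upper* if $p>0$ and *lower* if $p<0$. The points with fixed $(\alpha,p)$ form an *orbit*. By (3.4), $S$ has simple poles at the upper points with $m\le0$ and simple zeros at the lower points with $m\ge1$. It is finite and non-zero at the other points.

By (II), $r+t/r^+$ is rational in $e^x$, has only the poles of $V$, and tends to $1+t$ at both ends. It therefore equals $T$ for some formal series $\zeta$. So $R=e^\ell$ satisfies

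$$
r_0R^-+tR^+/r_0^+=TR.\tag{3.5}
$$

Consequently

$$
\psi_1(x)=e^{ibx/\hbar}S(x)R(x),\qquad \psi_2(x)=\psi_1(-x)
$$

are formal solutions of (3.2). Induction on the order in $t$, with descending induction on $m$, shows from (3.5) that the poles of $R$ are simple. Dividing by a constant and abbreviating $x_{\alpha,m}=x_{\alpha,1/2,m}$, we write

$$
R=1+\sum_{\alpha,\,m\ge1}\frac{c_{\alpha,m}}2\coth\frac{x-x_{\alpha,m}}2,\qquad c_{\alpha,m}=O(t^m).
$$

Thus $\psi_1$ has simple poles on the upper orbits and is regular on the lower ones. Its residues along an upper orbit solve the recursion in (3.3), with $m$ replaced by $\alpha m$. So do its values along a lower orbit. Both sequences are $O(w^{|m|})$ relative to the term $m=0$, so by uniqueness both are proportional to $u_{\alpha m}$. This has two consequences.

First, the formal $\zeta$ is the function of section 3.1, and

$$
c_{\alpha,m}=\frac{w^mu_{\alpha m}R(x_{\alpha,0})}{r_0'(x_{\alpha,0})\prod_{j=1}^{m-1}r_0(x_{\alpha,j})}.\tag{3.6}
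$$

Inserting (3.6) into $R(x_{\pm,0})$ gives a $2\times2$ linear system for these two values. By (3.1) and (3.3), its matrix is a convergent series $1+O(t)$. Hence $|c_{\alpha,m}|\le C_\gamma(C|t|)^m$ for small $w$, uniformly in $a$ up to $a=\sigma$. The poles of $R$ are dense on two vertical lines, and appendix A explains how to calculate with such series.

Second, along each orbit $j=(\alpha,p)$ there is a constant $\lambda_j$ such that

$$
{\rm Res}\,\psi_1=\lambda_j\psi_2\quad(\text{upper}),\qquad {\rm Res}\,\psi_2=\lambda_j\psi_1\quad(\text{lower}).\tag{3.7}
$$

Evaluating at $x_j=x_{\alpha,p,0}$, with the upper sign for upper orbits, we find

$$
\lambda_j={\rm Res}_{x_j}\,(s^\alpha\Theta)^{\pm1},\qquad
s=\frac{R(\sigma+i\pi)}{R(-\sigma+i\pi)},\qquad \Theta(x)=e^{2ibx/\hbar}\frac{S(x)}{S(-x)}.
$$

By (3.4),

$$
\Theta(x+i\pi)/\Theta(x-i\pi)=\tilde t/\tilde r(x)^2.\tag{3.8}
$$

So $|\lambda_j|\le C_\gamma(C\tilde t)^{|p|}$ for real $b$, by (3.1) applied to $1/\kappa$.

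### 3.3 Bound on membrane instantons

Let $\|P\|$ be the sum of the absolute values of the coefficients of $P$. We show that

$$
\|P_d^{\rm NS}\|\le C^d.\tag{3.9}
$$

Take ${\rm Re}\,\sigma=3$, ${\rm Re}\,a=0$ and $|{\rm Re}\,x|\le1$. The ratio $v=r/r_0$ solves $v=T/r_0-t/(r_0r_0^+v^+)$. Here $1/r_0$ is holomorphic and bounded, and $T/r_0=1+O(w)$. This is a contraction for $|w|\le c$, uniformly in $\hbar$.

Since $\ell^--\ell=\log v$, the coefficient of $e^{jx}$ in $\ell$ is $O(j^2e^{-|j|}/\gamma)$ for $j\ne0$. The constant mode drops out of (2.4), so $\partial_a\mathcal W_{\rm inst}=O(1/\gamma)$.

The coefficient of $t^j$ in $\mathcal W_{\rm inst}$ is a Laurent polynomial in $e^a$ of degree at most $2j$, and it vanishes at $a=\sigma$. It is therefore bounded by $C^j/\gamma$. By Cauchy's estimate in $e^{-\sigma}$, the coefficient of $t^je^{-d\sigma}$ in $\mathcal W$ is at most $C^d/\gamma$ for $j\le d$. Appendix B converts this into (3.9).

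It follows that there is a $\sigma_0$, independent of $\gamma$, such that $J^{\rm MB}$ is holomorphic for ${\rm Re}\,\sigma\ge\sigma_0$, $|a|\le1$, ${\rm Re}\,b\ge0$ and $|{\rm Im}\,b|\le1$. In this region

$$
|J^{\rm MB}|\le C(1+|\sigma|)/\gamma^2,\qquad |J^{\rm MB}(\sigma+h)-J^{\rm MB}(\sigma)|\le C(1+|\sigma|).\tag{3.10}
$$

The second bound contains no $\gamma$ because the shift commutes with $\mathcal E$, and $(e^{-ndh}-1)/[nh]$ is a trigonometric polynomial.

## 4 Topological string

In this section we prove (1.1) for Diophantine $\kappa$ and large $b$. We start with real parameters $\sigma\ge\sigma_0$, $0<a<\sigma$ and $b\gg1$, and with $z=\zeta(\sigma)/w$.

### 4.1 Worldsheet instantons

Let $\psi=(\psi_1,\psi_2)$, and write $f\wedge g=f_1g_2-f_2g_1$ for row vectors. We remove the poles of $\psi$ by an $h$-periodic matrix $Y$. With $\mathcal C(x)=1/(\kappa(e^{x/\kappa}-1))$, its rows are

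$$
\begin{aligned}
Y_1(x)&=(1,0)-\sum_{j\ \rm lower}\lambda_jY_2(x_j)\,\mathcal C(x-x_j),\\
Y_2(x)&=(0,1)-\sum_{j\ \rm upper}\lambda_jY_1(x_j)\,\mathcal C(x-x_j).
\end{aligned}\tag{4.1}
$$

Evaluation at the points $x_j$ gives a linear system with matrix $1+K$. Here $K_{ij}=\mathcal C(x_i-x_j)\lambda_j$ if exactly one of $i,j$ is upper, and $K_{ij}=0$ otherwise.

A diagonal conjugation turns the non-zero entries into $\sqrt{\lambda_i\lambda_j}/(\kappa\langle x_i-x_j\rangle)$. This matrix has small trace norm for large $b$, so the system is solvable. The function $\det Y$ is periodic, bounded and free of poles, hence equal to 1. By (3.7), $\Psi=\psi Y$ is a bounded holomorphic solution of (3.2) on $|{\rm Im}\,x|\le\hbar$.

Expanding in principal minors gives

$$
\tau:=\det(1+K)=\sum_{|I|=|I'|}\ \prod_{j\in I\cup I'}\lambda_j\ \Bigl(\det_{i\in I,\,j\in I'}\frac1{\kappa\langle x_i-x_j\rangle}\Bigr)^2,\tag{4.2}
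$$

where $I$ consists of upper indices and $I'$ of lower ones. Let $\tau_n$ collect the terms in which $I$ has $n$ more indices with $\alpha=+$ than $I'$ has.

We claim that $\tau_0$ is $Z_{\rm inst}$ at the worldsheet arguments. These are $\epsilon_1=-\epsilon_2=2\pi i/\kappa$ and $m_0=0$, with $(\sigma,a,b)$ divided by $\kappa$.

In $\tau_0$, the sets $I,I'$ are the Frobenius coordinates of a pair $\boldsymbol\nu$. Before division by $\kappa$, its boxes sit at $x_\square=\alpha\sigma+2\pi i\cdot(\text{content})$. The factor $s$ cancels. Applying (3.8) to each diagonal hook gives

$$
\prod_j\lambda_j=\tilde t^{|\boldsymbol\nu|}\prod_\square\tilde r(x_\square)^{-2},
$$

with $\tilde r'$ in place of $\tilde r$ for the diagonal boxes.

On the other hand, $[\epsilon_1]\mathcal K=\mathcal P-\mathcal H$, where $\mathcal P=\sum_Ie^{x_i/\kappa}$ and $\mathcal H=\sum_{I'}e^{x_j/\kappa}$. So (2.2) becomes

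$$
\sum_ve^v=\mathcal N(\mathcal K+\mathcal K^*)-(\mathcal P-\mathcal H)(\mathcal P-\mathcal H)^*.
$$

The weights come in an even number of pairs $\pm v$. Cauchy's determinant formula then gives

$$
\prod_v[v]=\prod_\square{}'\langle x_\square-\sigma\rangle^2\langle x_\square+\sigma\rangle^2\ \Bigl(\det\frac1{\langle x_i-x_j\rangle}\Bigr)^{-2},
$$

where the prime omits vanishing factors. The terms of (4.2) and (2.2) therefore agree, which proves the claim.

### 4.2 Variation of the mass

The Wronskian $\omega=w\,\Psi\wedge\Psi^+=w\,\psi\wedge\psi^+$ is periodic, holomorphic and bounded, so it is constant. Its limit at infinity shows that $\omega=1+O(t)$. The resolvent kernel is

$$
L^{-1}(x,y)=\frac{\Psi(x)\wedge\Psi(y)}{2i\hbar\,\omega\sinh(\pi(x-y)/\hbar)}.\tag{4.3}
$$

To see this, call the right side $\mathcal G$, and let $\mathcal G_0$ be the same expression with $\Psi=(e^{ibx/\hbar},e^{-ibx/\hbar})$. A Fourier transform shows that $\mathcal G_0=L_0^{-1}$. Both kernels have residue $\pm1/(2\pi iw)$ at $x=y\pm h$. Their difference is therefore holomorphic and decaying on the strip, and (3.2) gives $L_0(\mathcal G-\mathcal G_0)=-\zeta V\mathcal G$. Since ${\rm Re}\,L>0$ for large $b$, this proves (4.3).

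Let $\delta=\partial_a$ at fixed $\sigma,b,\hbar$, and let $\Omega=Y'Y^{-1}$. Taking the trace of $\delta T\,L^{-1}$ gives

$$
\delta\log\Xi=\frac1{2\pi i\omega}\int_{\mathbb R}\delta T\,\bigl(\psi'\wedge\psi+(\psi\Omega)\wedge\psi\bigr)\,dx.\tag{4.4}
$$

Define a matrix $\mathsf M$ by $\delta\psi=\psi\mathsf M$ and $\delta\psi^+=\psi^+\mathsf M$. Varying (3.2), and using that $\Omega$ is traceless and periodic, we obtain

$$
\delta T\,(\psi\Omega)\wedge\psi=-\omega\bigl({\rm tr}\,\mathsf M\Omega-{\rm tr}\,\mathsf M^-\Omega\bigr),\qquad
\delta T\,\psi_2^2=-\omega(\mathsf M_{12}-\mathsf M_{12}^-).\tag{4.5}
$$

Since $\Omega$ decays at both ends, the second term of (4.4) is the sum of the residues of ${\rm tr}\,\mathsf M\Omega$ in $-\hbar<{\rm Im}\,x<0$. This strip contains one point $\bar x_j$ of each orbit.

Near an upper point put $\xi=x-\bar x_j$ and $U=1+\lambda_je_{21}/\xi$, where $e_{21}$ is the matrix unit. Then $\psi U^{-1}$, $\psi^+U^{-1}$ and $UY$ are regular. So

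$$
\mathsf M=U^{-1}\hat{\mathsf M}U+\frac{\delta\lambda_j}\xi e_{21},\qquad \Omega=U^{-1}\hat\Omega U+\frac{\lambda_j}{\xi^2}e_{21},
$$

with $\hat{\mathsf M}$ and $\hat\Omega$ regular. The residue is

$$
\delta\lambda_j\,\Omega_{12}(\bar x_j)+\lambda_j\mathsf M_{12}'(\bar x_j).
$$

We next show that $\Omega_{12}(x_j)=\partial\log\tau/\partial\lambda_j$. Consider the functions $g_i(x)=\mathcal C(x-x_j)\,Y_1(x_j)\wedge Y_i(x)$. Comparing poles, we see that they satisfy (4.1) with the inhomogeneous terms replaced by $0$ and $\mathcal C(x-x_j)$. Hence $g_1(x_j)={\rm Tr}\,(1+K)^{-1}\partial K/\partial\lambda_j$. But also $g_1(x_j)=Y_1\wedge Y_1'(x_j)=\Omega_{12}(x_j)$.

The lower points are treated in the same way, with the indices 1 and 2 exchanged. Altogether $\delta\log\Xi=\delta\log\tau+\mathcal I$, where

$$
\mathcal I=\frac1{2\pi i\omega}\int_{\mathbb R}\delta T\,\psi'\wedge\psi\,dx+\sum_{\rm upper}\lambda_j\mathsf M'_{12}(\bar x_j)+\sum_{\rm lower}\lambda_j\mathsf M'_{21}(\bar x_j).\tag{4.6}
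$$

The factors $e^{\pm ibx/\hbar}$ cancel in the integral. In the $j$-th summand they leave an integer power of $t$ of order at least $|p|/\kappa$, multiplying a factor bounded by $C_\gamma C^{|p|}(1+b)$. Thus $\mathcal I$ is linear in $b$, with coefficients that are convergent power series in $t$, uniformly in $a$. We may evaluate it order by order.

### 4.3 Membrane instantons

Extend the terms upper and lower to the points $\pm a+2\pi ip+h\mathbb Z$. Let $\Gamma$ be the real line together with small circles, chosen so that it passes below all upper poles and above all lower poles. Only finitely many circles are needed at each order in $t$. If $f$ has limits at both ends, then

$$
\int_\Gamma f^\pm=\int_\Gamma f\pm h\,[f]_{-\infty}^{\infty}.
$$

At an upper point, $\psi'\wedge\psi=-\lambda_j\psi_2^2/\xi^2+\text{regular}$. Sum the second equation in (4.5) down the orbit, starting from $\bar x_j$. This shows that $\lambda_j\mathsf M_{12}'(\bar x_j)$ is the sum of the residues of $\delta T\,\psi'\wedge\psi/\omega$ at the points of the orbit below $\mathbb R$. The lower orbits are analogous. Hence (4.6) becomes

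$$
2\pi i\,\mathcal I=\omega^{-1}\int_\Gamma\delta T\,\psi'\wedge\psi .
$$

Put $\varphi=\log\psi_1$, $\varrho=\psi_2/\psi_1$ and $N=w\psi_1\psi_1^+\,\delta(\varphi^+-\varphi)$. Then

$$
\psi'\wedge\psi=-\psi_1^2\varrho',\qquad \delta T\,\psi_1^2=N-N^-,\qquad \varrho^+-\varrho=\frac\omega{w\psi_1\psi_1^+}.
$$

Summing by parts and using $r=w\psi_1^-/\psi_1$ gives

$$
2\pi i\,\mathcal I=\int_\Gamma\delta\log r\;(\varphi+\varphi^-)'\,dx.\tag{4.7}
$$

Insert $\varphi=ibx/\hbar+\log S+\ell$. By Parseval's formula, the terms without $\ell$ give $2\pi i\,\delta J_{\text{1-loop}}$, where

$$
J_{\text{1-loop}}=\frac{b(\sigma^2-a^2)}{\pi\hbar}+\frac12\int_{\mathbb R}\xi\hat f(\xi)^2\coth\frac{\hbar\xi}2\,d\xi.\tag{4.8}
$$

After shifts by $h$, the remaining terms are $2b[\delta\ell]_{-\infty}^\infty+\int_\Gamma f_{\partial_x}$. Here, for any derivation $D$, we define

$$
f_D=\delta\ell\,D\ell^+-D\ell\,\delta\ell^+-\delta\ell\,D\log\mathcal A+D\ell\,\delta\log\mathcal A,\qquad \mathcal A=r_0r_0^+/t .
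$$

Now choose $D=\mathcal E+(x-i\pi)\partial_x$, which commutes with shifts by $h$. Then

$$
f_D(x+2\pi i)-f_D(x)=2\pi i\,f_{\partial_x}(x),
$$

and $f_D\to-2b\,\delta\ell$ at both ends. Integrating between $\Gamma$ and $\Gamma+2\pi i$ gives

$$
2b[\delta\ell]_{-\infty}^\infty+\int_\Gamma f_{\partial_x}=-\sum_{p=1/2}{\rm Res}\,f_D.\tag{4.9}
$$

At a mass point $x_f$, $D\log\mathcal A$ is regular, while $\delta\log\mathcal A$ has residue $\delta x_f$. The residue of $f_D$ is therefore $\delta x_f\,\mathcal E[\ell(x_f)]$. By (2.4) these residues add up to $\mathcal E\delta\mathcal W_{\rm inst}$.

We claim that the other residues cancel. Near $x_{\alpha,m}$ the function $R$ has one formal zero $y$, the Bethe root. By (3.6), $y-x_{\alpha,m}$ has exact order $t^m$, so the points $y$ and $y-h$ are all distinct. The fixed poles of $R$ produce no poles in $\delta\ell$ or $D\ell$. At $y$ these two functions have residues $-\delta y$ and $-e$, where $e=\mathcal Ey-y+i\pi$.

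Put $\mathcal B=\ell^+-\ell^--\log\mathcal A$. The residues of $f_D$ at $y$ and $y-h$ add up to

$$
-\delta y\,D\mathcal B(y)+e\,\delta\mathcal B(y).\tag{4.10}
$$

At $R=0$, equation (3.5) is the Bethe equation $e^{\mathcal B(y)}=-1$. Differentiating it gives $\delta\mathcal B=-\delta y\,\mathcal B'$ and $D\mathcal B=-e\,\mathcal B'$ at $y$. So (4.10) vanishes.

Since $-\mathcal E\delta=\delta(1-\mathcal E)$, we have shown that

$$
\mathcal I=\delta\Bigl(J_{\text{1-loop}}+\frac{(1-\mathcal E)\mathcal W_{\rm inst}}{2\pi i}\Bigr).
$$

At $a=\sigma$ the bracket vanishes and $\Xi=\tau=1$. Integrating from there gives the exact factorization

$$
\Xi=\exp\Bigl(J_{\text{1-loop}}+\frac{(1-\mathcal E)\mathcal W_{\rm inst}}{2\pi i}\Bigr)\sum_{n\in\mathbb Z}\tau_n=:\sum_{n\in\mathbb Z}\Xi_n.\tag{4.11}
$$

### 4.4 Perturbative part and sum over shifts

From now on let $0<a<1$. The integral in (4.8) equals

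$$
G(0)+\tfrac12G(2a)+\tfrac12G(2\sigma)-G(\sigma+a)-G(\sigma-a).
$$

For $u>0$, closing the contour gives

$$
\begin{aligned}
G(u)&=\frac1{\pi\hbar}\Bigl[\frac{u^3}6+\Bigl(\frac{\pi^2}3-\frac{\hbar^2}{12}\Bigr)u\Bigr]+H(u),\\
H(u)&=\sum_{n\ge1}\Bigl[(1-u\partial_u-\hbar\partial_\hbar)\frac{e^{-nu}\cot(n\hbar/2)}{\pi n^2}-\frac{e^{-nu/\kappa}}{n\sin^2(\pi n/\kappa)}\Bigr].
\end{aligned}
$$

Collecting the polynomials with $\sigma+b=\mu_{\rm eff}$, we find

$$
J_{\text{1-loop}}=J^{\rm pert}+\tfrac12H(2\sigma)-\tfrac12H(2b)-H(\sigma+a)-H(\sigma-a).
$$

The $H$ terms are exactly the contribution of the explicit sum in (2.3) to $J^{\rm WS}+J^{\rm MB}$. Together with section 4.1, this proves $\Xi_0=e^J$.

For the other terms, continue (4.11) to ${\rm Re}\,\sigma\ge\sigma_0$. The exponent is holomorphic there by section 3.3 and the series for $H$. The weights $\lambda_j$ are holomorphic as well. They involve $s$ and double sine functions of $2\sigma$ and $\sigma\pm a$, whose zeros and poles have imaginary arguments.

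A term of $\tau_n$ depends on $b$ only through

$$
s^{2n}\,e^{4ibn\sigma/\hbar}\,\tilde t^{\,\sum|p|},\qquad \textstyle\sum|p|\ge n^2 .
$$

Therefore $\Xi_n$ is a convergent sum of terms $b^je^{\beta b}$ with

$$
{\rm Im}\,\beta={\rm Im}\,(\sigma+2\pi in)^2/(\pi\hbar).
$$

These imaginary parts are different for different $n$. In the whole sum, only finitely many $\beta$ have real part above any given bound, so the expansion of $\Xi$ as $b\to+\infty$ is unique. But $\Xi$ is unchanged by $\sigma\to\sigma+2\pi i$, since $\zeta$ is periodic. Hence $\Xi_n(\sigma)=\Xi_0(\sigma+2\pi in)$. This proves (1.1) for Diophantine $\kappa$ and large $b$.

## 5 General levels

The physical values of $\kappa$ are rational, and the physical values of $b$ are not large. To reach them we need a worldsheet analogue of (3.9), which we obtain from the determinant itself.

### 5.1 Bound on worldsheet instantons

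We show that

$$
\|P_d^{\rm top}\|\le C^d.\tag{5.1}
$$

Take ${\rm Re}\,\sigma\ge\sigma_0$ and $|a|\le1$. At the worldsheet arguments, the coefficient of $\tilde t^{|\boldsymbol\nu|}$ in (2.2) is bounded by $C^{|\boldsymbol\nu|}\prod_{\rm hooks}|\langle2\pi il\rangle|^{-2}$, where $l$ is the hook length. The Cauchy identity for Schur functions gives

$$
\sum_\nu y^{|\nu|}\prod_{\rm hooks}|\langle2\pi il\rangle|^{-2}=\exp\sum_n\frac{y^n}{n|\langle2\pi in\rangle|^2},
$$

which converges for $|y|<1$. So $e^{J^{\rm WS}}$ is holomorphic for ${\rm Re}\,b\ge b_0$, with $b_0$ independent of $\gamma$. It is also $h$-periodic in $\sigma$. The Gaussian decay of $e^{J^{\rm pert}}$ in $n$ and (3.10) now extend (1.1) analytically to this region, with $|{\rm Im}\,b|\le1$.

The polynomial $P_d^{\rm top}$ is periodic in $1/\kappa$, so we may choose $1/\kappa\in[10,11]$. Restrict the parameters to

$$
a\in i[-\pi\kappa,\pi\kappa],\qquad |{\rm Im}\,b|\le\pi\kappa/2,\qquad \sigma\in\Sigma:=\sigma_0+i[-\pi\kappa,\pi\kappa].
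$$

The phases of $e^{a/\kappa}$, $\tilde t$ and $e^{\sigma/\kappa}$ still take all values.

We first establish the Szegő-type limit

$$
\log\Xi=\frac{b(\sigma^2-a^2)}{\pi\hbar}+o({\rm Re}\,b)\qquad({\rm Re}\,b\to\infty),\tag{5.2}
$$

uniformly in all these parameters, including $\kappa$.

The symbol of $L_0^{-1}$ is $(1+e^{p-b})^{-1}(1+e^{-p-b})^{-1}$. It has modulus at most 1 and argument at most $\pi/10$ in absolute value. So $\rho/w$ is uniformly bounded, has numerical range in that sector, and has trace norm $O({\rm Re}\,b)$. Consequently $b^{-1}\log\Xi$ is locally bounded in $\zeta$, on the union of a small disc and the sector $|\arg\zeta|<\pi/3$.

The symbol is close to the indicator function of $[-{\rm Re}\,b,{\rm Re}\,b]$ away from the endpoints, and the Fourier transform of $V$ is integrable. Computing traces in momentum space therefore gives

$$
b^{-1}{\rm Tr}(\rho/w)^j\to(\pi\hbar)^{-1}\int V^j\,dx .
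$$

By Vitali's theorem, $b^{-1}\log\Xi\to(\pi\hbar)^{-1}\int\log(1+\zeta V)\,dx$. Enlarging $\sigma_0$ if necessary, $\zeta_0$ lies in the sector. At $\zeta=\zeta_0$ the integral is $\int\log r_0\,dx=\sigma^2-a^2$. The argument applies to any convergent sequence of parameters, so (5.2) is uniform.

From (2.5), $J^{\rm pert}=b(\sigma^2-a^2)/(\pi\hbar)+O(1)$. Hence $|\Xi e^{-J^{\rm pert}}|=e^{o({\rm Re}\,b)}$.

Let $\Phi=e^{J^{\rm WS}}e^{J^{\rm MB}}$. Write $\sigma+2\pi in=\sigma_n+jh$ with $\sigma_n\in\Sigma$. By (3.10), $\Phi(\sigma+2\pi in)=\Phi(\sigma_n)e^{O(n^2)}$. Moreover,

$$
{\rm Re}\bigl[J^{\rm pert}(\sigma+2\pi in)-J^{\rm pert}(\sigma)\bigr]=-\frac{2\,{\rm Re}\,b}\kappa\Bigl(n^2+\frac{n\,{\rm Im}\,\sigma}\pi\Bigr)+O(n^2).
$$

For large ${\rm Re}\,b$, equation (1.1) therefore implies

$$
\sup_\Sigma\bigl|\Phi-\Xi e^{-J^{\rm pert}}\bigr|\le Ce^{-{\rm Re}\,b/\kappa}\sup_\Sigma|\Phi|,
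$$

with $C$ independent of $\gamma$. So there is a $b_1$, also independent of $\gamma$, such that $0<|\Phi|\le e^{{\rm Re}\,b}$ on $\Sigma$ whenever ${\rm Re}\,b\ge b_1$.

Thus $J^{\rm WS}$ is holomorphic in the disc $|\tilde t|\le e^{-2b_1/\kappa}$. By (3.10), ${\rm Re}\,J^{\rm WS}\le C/\gamma^2$ on its boundary, and by (2.3), $J^{\rm WS}=O(\gamma^{-2})$ at its center. The Borel–Carathéodory inequality bounds the coefficient of $\tilde t^j$ by $C^{j+1}/\gamma^2$. Cauchy's estimate in $e^{-\sigma/\kappa}$ and appendix B now give (5.1).

### 5.2 Removing the restrictions

Let $(\kappa,a,b)$ range over a compact set, with no arithmetic condition on $\kappa$. Choose $\xi_0>0$ with $\xi_0\le\frac12\min(1,1/\kappa)$. In (2.6) take the contour along ${\rm Im}\,\xi=\pm(d^2+d|\sigma|)^{-1}$, closed at ${\rm Re}\,\xi=\xi_0$.

On this contour, (3.9) and the degree bounds in (I) give $|P_d^{\rm NS}|\le C^{d(1+{\rm Re}\,\xi)}$. The integral of $|\sin^2\pi\xi\,\sin\pi\kappa\xi|^{-1}$ over a unit length is $O((d^2+d|\sigma|)^2)$. In the sum in (2.6), the bound (5.1) controls the numerator by $Cd^4C^{dn}\sin^2(\pi n/\kappa)$. Hence, for large ${\rm Re}\,\sigma$,

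$$
|J_d|\le Cd^4(1+|\sigma|)^2\bigl(Ce^{-\xi_0{\rm Re}\,\sigma}\bigr)^d.
$$

So $\sum_dJ_d$ converges. It is holomorphic in $(\mu_{\rm eff},a,b)$ and continuous in $\kappa$. At $\mu+2\pi in$ it is $O((1+n^2)e^{-\xi_0{\rm Re}\,\mu})$, while ${\rm Re}\,J^{\rm pert}=-2n^2{\rm Re}\,\mu_{\rm eff}/\kappa+O(n)$. The sum over $n$ in (1.1) therefore converges locally uniformly for ${\rm Re}\,\mu>M$.

For Diophantine $\kappa$, the two sides of (1.1) agree on an open set of $(\mu,a,b)$. By analytic continuation they agree for all $a,b$ in the strips. Both sides are continuous in $\kappa$, and Diophantine numbers are dense. This proves the theorem. ∎

## 6 Discussions

We have proved the proposal of [1] for the $(2,1)$ model, including the perturbative part and the mirror map. At rational level the residues in (2.6) give the usual instanton series, whose coefficients are quadratic in $\mu_{\rm eff}$. The same estimates show that it converges.

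The lowest terms are easily compared with [1]. At $(\kappa,a,b)=(k/2,0,i\pi/2)$, equation (2.5) gives $C=1/(\pi^2k)$ and $B=-1/(12k)+k/12$ for the coefficients of $\mu_{\rm eff}^3/3$ and $\mu_{\rm eff}$. From $P_1=8(1+t)\cosh a\cosh\frac{m_0}2$ we obtain the leading instantons

$$
\frac{4\cos(\pi/k)}{\sin^2(2\pi/k)}\,e^{-2\mu_{\rm eff}/k},\qquad -2\cot\frac{\pi k}2\;e^{-\mu_{\rm eff}}.
$$

These are $\delta_1$ and $\gamma_1$ of [1]. The second has no term linear in $\mu_{\rm eff}$ because $\cosh b$ vanishes while $b\,\partial_b\cosh b$ does not.

Three statements are not proved here.

- The $(2,1,2,1)$ model is determined by the theorem, through $\det(1+z\rho^2)=\Xi(i\sqrt z)\,\Xi(-i\sqrt z)$. We have not shown that the result can be rewritten with the $E_7$ indices, as proposed in [1].
- For the ABJM theory we obtain (1.1) with the $D_5$ indices. We have not proved its equivalence with the local $\mathbb P^1\times\mathbb P^1$ expression of [5].
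- The rank deformations require the other three mass parameters of the $D_5$ curve, which our family does not contain.

The variation in section 4 used only the Baxter equation and its Bethe roots. It would be interesting to apply it to these cases and to the $(p,q)$ models with curves of higher genus.

## A Series with dense poles

In a fixed horizontal strip, consider sums

$$
f=f_{\rm hol}+\sum_j\sum_{l\le l_0}c_{j,l}(x-x_j)^{-l}.
$$

Here $x_j$ runs over the points $x_{\alpha,p,m}$ in the strip, and $c_{j,l}$ decays faster than any power of the label $m_j$. The functions $R,\psi,Y$ and their derivatives with respect to $a$ are of this form.

For $\kappa\in\mathcal D_\gamma$, two such points are at distance at least $c\gamma(|m_i|+|m_j|)^{-2}$. The distance from $x_j$ to a fixed line ${\rm Im}\,x\in\hbar\mathbb Z$ is at least $c\gamma(1+|m_j|)^{-2}$. Partial fractions therefore introduce only polynomial factors, and all rearrangements converge absolutely.

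It follows that these sums form an algebra closed under differentiation, and that they are smooth on those lines. Each has a formal Laurent expansion at every $x_j$, compatible with products, and is holomorphic if all its polar parts vanish. The residue theorem holds term by term. Finally, an identity between such sums which depend holomorphically on $w$ holds as soon as it holds order by order. This applies in particular to (3.5) and (3.7).

## B From free energies to BPS indices

Let $\theta=\kappa$ for $\mathcal W$ and $\theta=1/\kappa$ for $J^{\rm WS}$. By (I), the coefficient of $e^{-d\sigma}$ in $\mathcal W$, or of $e^{-d\sigma/\kappa}$ in $J^{\rm WS}$, is 1-periodic in $\theta$. It is a polynomial of degree at most $d$ in $t$ or $\tilde t$, respectively. Suppose that its coefficients are at most $C^d/\gamma^2$ for imaginary $a$ and $\theta\in\mathcal D_\gamma$.

If $\theta\in\mathcal D_\gamma$, then $n\theta\in\mathcal D_{\gamma/n^2}$. Möbius inversion of the multi-covering sum therefore gives $|P_d|\le C^d/\gamma^2$ for $\theta\in\mathcal D_\gamma$, when the other exponentiated variables have modulus one.

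The complement of $\mathcal D_\gamma$ has measure $O(\gamma)$ in each period, so every $\theta$ lies within $O(\gamma)$ of $\mathcal D_\gamma$. Since $P_d$ is a trigonometric polynomial in $\theta$ of degree $O(d^2)$, Bernstein's inequality gives

$$
\sup|P_d|\le C^d/\gamma^2+C\gamma d^2\sup|P_d|.
$$

Choosing $\gamma=c/d^2$ gives $\sup|P_d|\le C^d$ with a larger $C$. The number of monomials in $P_d$ is polynomial in $d$, so $\|P_d\|\le C^d$ as well.
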